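\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\la}{\lambda}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\N}{\mathsf{N}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Imm}{Imm}

\begin{document}

\title{Splitting the cube of a Schur function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Littlewood's SXP rule expresses every plethysm coefficient as a signed sum
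divided by a factorial. Carr\'e and Leclerc removed the signs and the
denominator for the symmetric and exterior squares of a Schur function.
We do the same for cubes: for every skew shape $\theta$ we give a positive
tableau rule for the Schur expansions of $h_3\circ s_\theta$ and
$e_3\circ s_\theta$. In particular, plethysm coefficients with an outer
partition of size three lie in $\#\mathsf{P}$.
The proof rests on a structure theorem which converts the tableaux in
Blasiak's expansion of three-component LLT polynomials into colourings of
planar graphs. The same theorem shows that $A_2$-web immanants of
Jacobi--Trudi matrices are Schur positive, answering a question of
Pylyavskyy. We also obtain positive rules for the cubes of the universal
orthogonal and symplectic characters.
\end{abstract}

\maketitle

\section{Introduction}

The cube of a skew Schur function decomposes as
\[
s_\theta^3=h_3\circ s_\theta+2\,s_{(2,1)}\circ s_\theta+e_3\circ s_\theta,
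\]
where $\circ$ denotes \emph{plethysm}. The first and last summands are the
characters of the symmetric and exterior cubes of a representation of
$\mathrm{GL}_n$. The Littlewood--Richardson rule expands the left-hand side in
Schur functions, but does not say to which summand a given term belongs.
For squares this question was answered by Carr\'e and Leclerc in 1995
\cite{CL95}. Our main result, Theorem~\ref{Thm_main}, answers it for cubes,
with no restriction on $\theta$. We first recall the earlier work on which
the solution builds.

\subsection{Historical background}
To find a combinatorial interpretation of the coefficients
$\langle s_\mu\circ s_\la,s_\nu\rangle$ is an old problem, a central case of
which is the ninth on Stanley's list \cite{Stanley00}. If the outer function
is a power sum then the expansion is given by Littlewood's \emph{SXP rule}
\cite{Littlewood51},
\begin{equation}\label{Eq_SXP}
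p_t\circ s_\la=\sum_{\nu}\sgn_t(\nu)\,
c^\la_{\nu^{(0)},\dots,\nu^{(t-1)}}\,s_\nu .
\end{equation}
Here $\nu$ runs over partitions with empty $t$-core, $\sgn_t(\nu)=\pm1$, and
the Littlewood--Richardson coefficient is indexed by the $t$-quotient of $\nu$.
We refer to Albion \cite{Albion25} for the history of \eqref{Eq_SXP} and for
its relation to character factorisations. Expanding $s_\mu$ in power sums
gives a formula for every plethysm coefficient; for instance
\[
h_3\circ s_\la=\tfrac16\big(s_\la^3+3s_\la\,(p_2\circ s_\la)
+2\,p_3\circ s_\la\big).
\]
The difficulty is to remove the signs and the denominator.

For $\abs{\mu}=2$ this is what Carr\'e and Leclerc achieved; see also
van Leeuwen \cite{vL00}. They expanded $s_\la^2$ over Yamanouchi domino
tableaux and showed that the parity of a statistic, the spin, separates
$h_2\circ s_\la$ from $e_2\circ s_\la$. Lascoux, Leclerc and Thibon
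\cite{LLT97} extended spin to ribbon tableaux. They obtained a $q$-analogue of
$s_\la^t$, now called an LLT polynomial, which reduces to $p_t\circ s_\la$ at
a primitive $t$-th root of unity. For $t=3$ its Schur expansion was found by
Blasiak \cite{Blasiak16}, using Lam's ribbon Schur operators \cite{Lam08}.

Together these results give positive rules for $s_{(2,1)}\circ s_\la$ and for
the sum $(h_3+e_3)\circ s_\la$. They do not separate $h_3$ from $e_3$, and no
condition on the spin alone can do so. Indeed, for $\la=(2)$ the coefficient
of $q^3$ is $s_{(4,2)}+s_{(4,1,1)}+s_{(3,3)}$, of which the first term lies in
the symmetric cube and the other two in the exterior cube. Formulae for these
cubes go back to Thrall when $\la$ is a single row \cite{Thrall42,CGR84}.
More recently, Pak, Panova and Swanson \cite{PPS25} treated all plethysm
coefficients in which $\nu$ has two rows, and Christandl, Harrow, Panova,
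Posta and Walter \cite{CHPPW26} gave a polynomial-time algorithm when both
$\abs{\mu}$ and the length of $\nu$ are bounded. We know of no earlier
positive rule for $h_3\circ s_\la$ or $e_3\circ s_\la$ valid for all $\la$
and $\nu$.

\subsection{The rule for cubes}\label{Sec_rule}
Write each integer as $3c+a$ with $a\in\{1,2,3\}$, and call $c$ its
\emph{level} and $a$ its \emph{colour}. Diagrams are drawn in the English
convention, and the cell $(i,j)$ has \emph{content} $j-i$. A \emph{diagonal}
consists of the cells of one content. A \emph{content word} of a skew shape
$\theta$ lists the contents of the cells containing $1,2,3,\dots$ in some
standard tableau of shape $\theta$. Let $W(\theta)$ be the set of words in the
integers such that, for each colour, the levels of the letters of that colour
form a content word of $\theta$.

An \emph{inversion} of a word $w$ is a pair $i<j$ with $w_i-w_j\in\{1,2\}$,
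and $\inv(w)$ is the number of inversions. Let $d(\theta)$ be the number of
pairs $(x,y)$ of distinct cells of $\theta$ such that $x$ is weakly north-west
of $y$ and the content of $x$ exceeds that of $y$ by $0$ or $1$. For
$w\in W(\theta)$ we set
\[
\spin(w):=\inv(w)-3d(\theta).
\]

A \emph{square-strict tableau} is a filling $T$ of a Young diagram $\sh(T)$
with integers, strictly increasing along rows and columns, with the following
property. In each $2\times2$ square either the south-east entry exceeds the
north-west entry by at least four, or the square is one of
\begin{equation}\label{Eq_squares}
\begin{bmatrix} m&m+1\\ m+2&m+3\end{bmatrix}\ \text{(\emph{row type})},
\qquad
\begin{bmatrix} m&m+2\\ m+1&m+3\end{bmatrix}\ \text{(\emph{column type})}.
\end{equation}
The word $w(T)$ is obtained by reading the diagonals from south-west to
north-east. Within a diagonal any order may be used, provided that $m+3$ is
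read before $m$ in a square of row type and after $m$ in a square of column
type. Nothing below depends on the remaining choices. Let $\B(\theta)$ be the
set of square-strict tableaux with $w(T)\in W(\theta)$, and put
$\spin(T):=\spin(w(T))$. These are Blasiak's tableaux for $s_\theta^3$.

The connected components of the set of cells of $T$ of a given level are
called the \emph{ribbons} of $T$. We order them by level, and within a level
from south-west to north-east. A ribbon with three cells which is neither a
row nor a column lies in a unique $2\times2$ square. We call it a \emph{free
tromino} unless the fourth cell of this square belongs to $T$ and its level
differs from that of the ribbon by one. The \emph{bit} of a free tromino is
$0$ if the entry at its south-west end is smaller than the entry at its
north-east end, and $1$ otherwise. Listing the bits in order gives the
\emph{bit word} of $T$.

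We say that $T\in\B(\theta)$ is \emph{leading} in the following two cases.
\begin{enumerate}
\item[(a)] Some ribbon has size not divisible by three, and the multiset of
colours in the first such ribbon is $\{1\}$, $\{1,2\}$ or $\{1,1,2,3\}$.
\item[(b)] Every ribbon has size divisible by three, and for some $r\geq0$ the
bit word either equals $(10)^r$ or begins with $(10)^r00$.
\end{enumerate}

\begin{theorem}\label{Thm_main}
For every skew shape $\theta$,
\[
h_3\circ s_\theta=\sum_{\substack{T\in\B(\theta)\ \mathrm{leading}\\
\spin(T)\ \mathrm{even}}}s_{\sh(T)},\qquad
e_3\circ s_\theta=\sum_{\substack{T\in\B(\theta)\ \mathrm{leading}\\
\spin(T)\ \mathrm{odd}}}s_{\sh(T)},
\]
and $s_{(2,1)}\circ s_\theta$ is the sum of $s_{\sh(T)}$ over all
$T\in\B(\theta)$ with $\spin(T)\equiv1\pmod 3$.
\end{theorem}

As explained above, it is the two displayed formulae which are new. Every
condition on $T$ can be checked in polynomial time. Thus, with partitions
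written in unary, the function
$(\la,\nu)\mapsto\langle s_\mu\circ s_\la,s_\nu\rangle$ lies in $\#\mathsf{P}$
for each partition $\mu$ of three.

For an example take $\theta=(3,2)/(1,1)$, so that $s_\theta=s_{(2,1)}$ and
$d(\theta)=1$. There are nine tableaux of shape $(4,2,2,1)$ in $\B(\theta)$.
The leading ones are
\[
\begin{matrix}1&2&3&9\\4&7\\5&8\\6\end{matrix}\qquad\qquad
\begin{matrix}1&3&7&9\\2&6\\4&8\\5\end{matrix}\qquad\qquad
\begin{matrix}1&3&8&9\\2&6\\4&7\\5\end{matrix}
\]
with spins $4$, $4$ and $3$. Hence $s_{(4,2,2,1)}$ occurs twice in
$h_3\circ s_{(2,1)}$ and once in $e_3\circ s_{(2,1)}$.

The definition of $\B(\theta)$ depends on the order of the three colours,
whereas plethysm concerns the symmetric group which permutes them. Most of our
work goes into restoring this symmetry. We show in Theorem~\ref{Thm_factor}
that the tableaux fall into classes, each of which is the set of \emph{all}
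colourings of a planar graph together with a free choice of bits.

This has a second consequence. Temperley--Lieb immanants of Jacobi--Trudi
matrices are Schur positive by work of Haiman and of Rhoades and Skandera
\cite{Haiman93,RS06}, and Nguyen and Pylyavskyy found a rule for their
expansion \cite{NP24}. Pylyavskyy introduced their $\mathfrak{sl}_3$
analogues, the web immanants, and asked whether these are also Schur positive
\cite[\S8]{Pyl10}.

\begin{theorem}\label{Thm_webIntro}
Every $A_2$-web immanant of a generalised Jacobi--Trudi matrix is Schur
positive.
\end{theorem}

The explicit expansion is Theorem~\ref{Thm_web} below.

\subsection{Summary of the paper}
Section~\ref{Sec_words} states Blasiak's theorem and studies the effect on
spin of exchanging two colours. In Section~\ref{Sec_ribbons} we classify the
ribbons of a tableau and the ways in which they fit together.
Section~\ref{Sec_factor} contains the factorisation theorem and the proof of
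Theorem~\ref{Thm_main}. Web immanants and universal characters are treated in
Section~\ref{Sec_var}.

\section{Words, beads and LLT polynomials}\label{Sec_words}

Our notation for symmetric functions is that of \cite{Macdonald95}. Beyond the
standard theory, the only result assumed in the proof of
Theorem~\ref{Thm_main} is Theorem~\ref{Thm_Blasiak}.

\subsection{Preliminaries}
For a triple $\bth=(\theta^1,\theta^2,\theta^3)$ of skew shapes let $W(\bth)$
be the set of words in which the levels of the letters of colour $a$ form a
content word of $\theta^a$, for each $a$. We abbreviate
$(\theta,\theta,\theta)$ to $\theta$.

The cells on two consecutive diagonals of a skew shape form a chain under the
north-west to south-east order. A sequence is a content word if and only if,
for every $c$, its restriction to $\{c,c+1\}$ lists the contents along the
corresponding chain. Call two words \emph{equivalent} if they have the same
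restriction to $\{m,m+3\}$ for every $m$. Call a word \emph{nonzero} if both
$m-3$ and $m+3$ occur between any two occurrences of $m$. Being nonzero and
belonging to $W(\bth)$ are properties of the equivalence class, and every word
in $W(\bth)$ is nonzero.

The \emph{LLT polynomial} of $\bth$ is
\begin{equation}\label{Eq_LLT}
G_{\bth}(q):=\sum q^{\inv(w^1w^2\cdots)}x_1^{l(w^1)}x_2^{l(w^2)}\cdots,
\end{equation}
summed over all sequences of strictly increasing words $w^1,w^2,\dots$ whose
concatenation lies in $W(\bth)$, with $l$ denoting length. Such sequences are
the same thing as triples $(T_1,T_2,T_3)$ of semistandard tableaux of shapes
$\theta^1,\theta^2,\theta^3$: the word $w^i$ contains $3c+a$ when $T_a$ has an
entry $i$ in a cell of content $c$.

\begin{theorem}[{\cite[Theorem~1.1 and Corollary~4.3]{Blasiak16}}]
\label{Thm_Blasiak}
We have
\[
G_{\bth}(q)=\sum_T q^{\inv(w(T))}s_{\sh(T)}.
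\]
The sum is over the fillings $T$ of Young diagrams which increase strictly
along rows and columns, increase by at least three along diagonals, and
satisfy $w(T)\in W(\bth)$. Here $w(T)$ is read by diagonals from south-west to
north-east, and in a square with diagonal entries $m$ and $m+3$ the latter is
read first if and only if the south-west entry is $m+2$.
\end{theorem}

This allows two more kinds of square than \eqref{Eq_squares}, but they never
contribute. For a cell $x=(i,j)$ we write $x^\pm:=(i\pm1,j\pm1)$. The
\emph{square of $x$} is the $2\times2$ square with corners $x$ and $x^+$.

\begin{lemma}\label{Lem_bad}
Every tableau in the sum of Theorem~\ref{Thm_Blasiak} is square-strict.
\end{lemma}
\begin{proof}
Otherwise there is a square with diagonal entries $m,m+3$ whose south-west
cell $x$ and north-east cell $y$ hold the same entry $k$. Choose one on the
lowest possible diagonal. Both $k-3$ and $k+3$ are read between $x$ and $y$,
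and neither can lie on the diagonal containing $m$ and $m+3$.

Suppose that $k=m+1$. A letter $k-3$ at $y^-$ would be read after $y$, since
the square of $y^-$ has south-west entry $m=k-1$. So $k-3$ lies at $x^-$ and
is read after $x$. The square of $x^-$ then has south-west entry $k-1$, which
equals its north-east entry $m$. This contradicts our choice.

Suppose that $k=m+2$. A letter $k+3$ at $y^+$ would be read after $y$, since
the square of $y$ has south-west entry $m+3=k+1$. So $k+3$ lies at $x^+$ and
is read after $x$. The square of $x$ then has south-west and north-east
entries equal to $k+1$, again a contradiction.
\end{proof}

\subsection{Exchanging colours}\label{Sec_Kempe}
A \emph{pattern} is a sequence $P=((c_1,k_1),\dots,(c_n,k_n))$ with
$c_t\in\mathbb{Z}$ and $k_t\in\{1,2,3\}$. A \emph{colouring} of $P$ is a
sequence $A=(A_1,\dots,A_n)$ of subsets of $\{1,2,3\}$ with $\abs{A_t}=k_t$.
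Its word $v(A)$ is a concatenation of $n$ \emph{blocks}, the $t$-th of which
lists the letters $3c_t+a$, $a\in A_t$, in increasing order. Let
$\Col(P;\bth)$ be the set of colourings with $v(A)\in W(\bth)$. For
$A\in\Col(P;\theta)$ we write $\spin(A):=\spin(v(A))$, and we set
\[
g_P(q):=\sum_{A\in\Col(P;\theta)}q^{\spin(A)}.
\]

A block is \emph{full} if it has three letters, and $P$ is full if all its
blocks are. If $P$ is not full, take the least level at which a non-full block
occurs. The first non-full block of that level is the \emph{pivot}. A
colouring is \emph{leading} if it gives the pivot the set $\{1\}$ or
$\{1,2\}$.

Patterns are the ladder webs of \cite{CKM14}, and $g_P$ is a form of the state
sum of Murakami, Ohtsuki and Yamada \cite{MOY98}. The next proof uses Kempe's
exchange of two colours along a cycle, a device applied to such state sums by
Robert and Wagner \cite{RW20}.

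\begin{prop}\label{Prop_Kempe}
Let $P$ be a pattern and $\theta$ a skew shape.
\begin{enumerate}
\item[(i)] If $P$ is full and $A\in\Col(P;\theta)$ then $\spin(A)=0$.
\item[(ii)] If $P$ is not full then $g_P(q)=(1+q+q^2)\sum_A q^{\spin(A)}$,
summed over the leading $A\in\Col(P;\theta)$.
\item[(iii)] The value $g_P(-1)$ is the number of $A\in\Col(P;\theta)$ in
which every block contains both or neither of the colours $1$ and $2$.
\end{enumerate}
\end{prop}
\begin{proof}
For colours $a<b$ let $\inv_{ab}$ count the inversions of $v(A)$ between
letters of these two colours. If $a$ and $b$ occur in the same blocks then
$\inv_{ab}=d(\theta)$ by the definition of $d(\theta)$. This proves (i).

Write $\theta=\la/\kappa$ and represent a partition by its Maya diagram, so
that $\kappa$ has beads at the positions $\kappa_i-i+\frac12$. Adding a cell
of content $c$ moves a bead from $c-\frac12$ to the vacant position
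$c+\frac12$. The \emph{ladder} of $P$ is the plane graph with vertices $(x,t)$
for $x\in\mathbb{Z}+\frac12$ and $0\leq t\leq n+1$, upward edges
$(x,t)\to(x,t+1)$, and \emph{rungs} $(c_t-\frac12,t)\to(c_t+\frac12,t)$ for
$1\leq t\leq n$. An element of $\Col(P;\theta)$ consists of one family of
disjoint paths for each colour, leading from the beads of $\kappa$ to those of
$\la$, such that the $t$-th rung is used by $k_t$ colours.

A letter $3c+b$ in block $t$ forms an inversion with each later $3c+a$ and
each earlier $3(c+1)+a$. Up to a constant depending only on $\theta$ and $c$,
the number of these is the number of departures of colour $a$ from
$c+\frac12$ minus the number of arrivals there, counted up to and including
step $t$. Hence
\begin{equation}\label{Eq_invab}
\inv_{ab}=C(\theta)-u_{ab},
\end{equation}
where $C(\theta)$ is a constant and $u_{ab}$ counts the rungs used by $b$ for
which the edge above the right end is used by $a$.

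Now let $b=a+1$. Keep the edges used by exactly one of $a$ and $b$, and
reverse those used by $a$. At each vertex the indegree now equals the
outdegree, and the ladder has no vertex of degree greater than three. So the
kept edges form disjoint oriented simple closed curves. Exchanging $a$ and $b$
along one curve $\Gamma$ gives another element of $\Col(P;\theta)$, with the
same curves but with $\Gamma$ reversed. We claim that
\begin{equation}\label{Eq_claim}
\text{reversing an anticlockwise curve lowers the spin by one.}
\end{equation}

As $a$ and $b$ are consecutive, the number of inversions involving the third
colour does not change. Write $[ES]$ for the number of turns of $\Gamma$ from
east to south, and likewise for other turns. Apart from rungs used by both
colours, $u_{ab}$ counts the turns from east to south on all the curves. So
reversing $\Gamma$ increases $u_{ab}$ by $[NW]-[ES]$. A path of colour $a$
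leaves $\Gamma$, upwards, exactly at the turns $ES$ and $NW$. It joins
$\Gamma$, from below, exactly at the turns $WN$ and $SE$. The edge along which
it does so lies to the left of $\Gamma$, and hence inside $\Gamma$, precisely
for $ES$ and $WN$. Every path entering the interior must leave it, so
$[ES]=[WN]$. Finally $[NW]-[WN]$ is the turning number of $\Gamma$, which is
$1$. With \eqref{Eq_invab} this proves \eqref{Eq_claim}.

For (ii), let the pivot be block $t$, of level $c$, and suppose that $A_t$
contains exactly one of $a$ and $b$. By the definition of the pivot no kept
edge lies to the left of the line $x=c-\frac12$, nor on this line below height
$t$. The curve through the $t$-th rung therefore contains the edge above the
left end of the rung, and this is one of its leftmost edges. The curve is
anticlockwise if and only if this edge points down, that is, if and only if
$b\in A_t$. Reversing this curve thus gives bijections, each lowering the spin
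by one, between the colourings whose pivot has the successive sets in
\[
\{3\}\to\{2\}\to\{1\}\qquad\text{or}\qquad\{2,3\}\to\{1,3\}\to\{1,2\}.
\]

For (iii) take $(a,b)=(1,2)$ and reverse the curve containing the lowest kept
rung. This is an involution which changes the parity of the spin. It is
defined unless the colours $1$ and $2$ occur in the same blocks. In that case
$\inv_{12}=d(\theta)$ and $\inv_{13}=\inv_{23}$, so the spin is even.
\end{proof}

\subsection{Three specialisations}
Let $\xi$ be a primitive cube root of unity. By Theorem~\ref{Thm_Blasiak} and
Lemma~\ref{Lem_bad},
\[
F_\theta(q):=q^{-3d(\theta)}G_\theta(q)
=\sum_{T\in\B(\theta)}q^{\spin(T)}s_{\sh(T)}.
\]
Evaluations of the following kind are known \cite{LLT97,Iijima13}. We include
a proof in our normalisation.

\begin{lemma}\label{Lem_spec}
We have $F_\theta(1)=s_\theta^3$, $F_\theta(-1)=s_\theta\,(p_2\circ s_\theta)$
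and $F_\theta(\xi)=p_3\circ s_\theta$.
\end{lemma}
\begin{proof}
The first equality is clear from \eqref{Eq_LLT}. For the others, group the
terms of \eqref{Eq_LLT} according to the multiset of levels in each $w^i$.
Cutting each $w^i$ into its levels identifies a group with $\Col(P;\theta)$
for some pattern $P$. By Proposition~\ref{Prop_Kempe}, what remains at $q=-1$
is the sum over triples with $T_1=T_2$, and what remains at $q=\xi$ is the sum
over triples with $T_1=T_2=T_3$, each with coefficient one.
\end{proof}

\section{Ribbons and bricks}\label{Sec_ribbons}

Throughout this section $T$ is a square-strict tableau with nonzero word, or
briefly a \emph{nonzero tableau}. Here we allow $T$ to have skew shape, so that
two symmetries are available. \emph{Transposition} reverses $w(T)$. The
\emph{half-turn} rotates $T$ through $180^\circ$ and replaces each entry $m$
by $4-m$. It reverses $w(T)$, negates levels, and exchanges the colours $1$
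and $3$. Both preserve the class of nonzero tableaux.

\subsection{Classification of ribbons}
A diagonal contains at most one cell of each level. The cells of two
consecutive diagonals form a zigzag along which the entries increase, by at
least three every two steps. Thus two cells of equal level on consecutive
diagonals are adjacent. It follows that each ribbon is a path of east steps
$\E$ and north steps $\N$, and that the ribbons of one level occupy disjoint
intervals of diagonals. The \emph{colour word} of a ribbon lists its colours
from south-west to north-east. It determines the shape, since ascents are
east steps and descents are north steps.

When discussing a ribbon $X$ of level $c$ we write $a^-$, $a$ and $a^+$ for
the letters of colour $a$ and levels $c-1$, $c$ and $c+1$. If the diagonal of
$z\in X$ contains a cell of level $c+1$, then this cell is $z^+$ and its
colour is at least that of $z$. Let $x$ and $y$ be consecutive occurrences, in
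this order, of a colour $a$ in $X$. Since $a^+$ is read between them, we have
the following alternatives.
\begin{enumerate}
\item[$(*)$] The letter $a^+$ lies at $z^+$ for some $z\in X$ of colour less
than $a$ between $x$ and $y$; or it lies at $x^+$ and the square of $x$ has
column type; or it lies at $y^+$ and the square of $y$ has row type.
\end{enumerate}
For $a=1,2$ this gives the first two statements below. The half-turn gives
the other two.
\begin{enumerate}
\item[(R1)] If $a=1$ then $x$ is the middle of a factor $213$ or $y$ is the
middle of a factor $312$, with $1^+$ at $x^+$ or $y^+$ respectively.
\item[(R2)] If $a=2$ then $x$ is preceded by $3$, or $y$ is followed by $3$,
or $2^+$ lies at $z^+$ for a cell $z$ of colour $1$ between them.
\item[(R3)] If $a=3$ then $x$ is the middle of a factor $231$ or $y$ is the
middle of a factor $132$.
\item[(R4)] If $a=2$ then $x$ is preceded by $1$, or $y$ is followed by $1$,
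or $2^-$ lies at $z^-$ for a cell $z$ of colour $3$ between them.
\end{enumerate}

\begin{lemma}\label{Lem_ribbons}
A ribbon with a repeated colour has, up to reversal, one of the colour words
\begin{equation}\label{Eq_long}
1312,\qquad 2312,\qquad 2313,\qquad 231312.
\end{equation}
\end{lemma}
\begin{proof}
By (R1) and (R3) there is no factor $121$ or $323$. Then (R4) and (R2) exclude
$212$ and $232$. So a $2$ which is not at an end of the word lies in a factor
$123$ or $321$.

Suppose that a factor $1231$ occurs in $T$. Choose one of greatest level, in
the cells $x_1,\dots,x_4$. By (R1) the ribbon continues with a cell $x_5$ of
colour $2$, and $x_4^+$ holds $1^+$. For the two $2$'s only the last
alternative in $(*)$ remains. Hence the ribbon continues with a cell $x_6$ of
colour $3$, and $x_5^+$ holds $2^+$. Now apply $(*)$ to the two $3$'s. The
cells $x_4^+$ and $x_5^+$ do not hold $3^+$. The square of $x_3$ does not have
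column type, because its north-east cell $x_4^+$ holds $1^+$. So the square of
$x_6$ has row type. Then $x_4^+,x_5^+,x_6^+$ and the cell above $x_6^+$ form a
factor $1231$ of the next level, a contradiction. By symmetry $1321$, $3123$
and $3213$ do not occur either.

Consequently a colour word other than $123$ and $321$ is an alternating word
in $1$ and $3$, possibly with a $2$ attached at either end. By (R1) and (R3)
each factor $131$ or $313$ is adjacent to a $2$. Up to reversal, the words
with a repeated letter which remain are those in \eqref{Eq_long} together with
$21312$ and $23132$.

The last two are exchanged by the half-turn, so consider $21312$, in the cells
$x_1,\dots,x_5$. By (R4) the cell $x_3^-$ holds $2^-$. The letter $1^-$ read
between the two $1$'s thus lies at $x_2^-$ or $x_4^-$, and after transposing
we may assume that it lies at $x_2^-$. The square of $x_2^-$ is then one of
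\eqref{Eq_squares} and its north-east cell is $x_3^-$, so its south-west cell
$x_1^-$ holds $3^-$. But now the entries of $x_1^-$ and $x_1$ differ by only
two.
\end{proof}

We call the ribbons of Lemma~\ref{Lem_ribbons} \emph{long}, and all others,
which have at most three cells, \emph{short}. The possible step words of a
ribbon are therefore
\begin{equation}\label{Eq_steps}
\varnothing,\ \E,\ \N,\ \E\E,\ \N\N,\ \E\N,\ \N\E,\ \E\N\E,\ \N\E\N,\
\E\N\E\N\E,\ \N\E\N\E\N.
\end{equation}

\subsection{Locked pairs}\label{Sec_locked}
Let $X$ and $Y$ be ribbons of levels $c$ and $c+1$ which share a diagonal.
Then $Z:=\{z\in X:z^+\in Y\}$ is a subpath of $X$, with step word $\zeta$ say.
If $z$ is the last cell of $Z$ then the cell east of $z$ has level $c$ or
$c+1$. So exactly one of the two ribbons continues beyond the shared
diagonals, either $X$ by an east step or $Y$ by a north step. In the same way
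exactly one of them begins before the shared diagonals, and either $X$ enters
them by a north step or $Y$ enters them by an east step. This gives four
cases, and \eqref{Eq_steps} limits $\zeta$ in each:
\begin{equation}\label{Eq_cases}
\begin{array}{lll}
X=\cdots\N\zeta\E\cdots, & Y=\zeta, &
\zeta\in\{\varnothing,\E\N\};\\
X=\zeta, & Y=\cdots\E\zeta\N\cdots, &
\zeta\in\{\varnothing,\N\E\};\\
X=\cdots\N\zeta, & Y=\zeta\N\cdots, &
\zeta\in\{\varnothing,\N,\E,\E\N\E\};\\
X=\zeta\E\cdots, & Y=\cdots\E\zeta, &
\zeta\in\{\varnothing,\E,\N,\N\E\N\}.
\end{array}
\end{equation}
We call the pair \emph{plain} in the third case if
$\zeta\in\{\varnothing,\N\}$, and in the fourth case if
$\zeta\in\{\varnothing,\E\}$. All other pairs in \eqref{Eq_cases} are
\emph{locked}. These notions are preserved by both symmetries.

By inspection, dominoes and straight trominoes are never locked. A tromino
$\N\E$ can be locked only in the role of $X$, and the pair is locked exactly
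when $Z$ contains its middle cell. The half-turn gives the corresponding
statement for $\E\N$. Thus the free trominoes are precisely the bent trominoes
which belong to no locked pair.

A \emph{brick} is a sequence of ribbons $X_0,\dots,X_r$ of consecutive
increasing levels, with $r\geq1$, in which successive ribbons are locked,
$X_0$ and $X_r$ are short, and all the others are long. To describe the bricks
we name the following colour words:
\[
\begin{array}{c|ccc}
a & L_a & S_a & J_a\\\hline
1 & 312 & 1312 & 132\\
2 & 312 & 2312 & 231\\
3 & 213 & 2313 & 231
\end{array}
\]

\begin{prop}\label{Prop_bricks}
A ribbon is locked to at most one ribbon of each neighbouring level, and every
long ribbon and every locked pair belongs to a unique brick. Up to
transposition a brick has one of the following forms, in which the number of
long ribbons may be zero.
\begin{enumerate}
\item[(II)] For some colour $a$, its ribbons are
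$(a\text{ or }L_a),S_a,\dots,S_a,(a\text{ or }J_a)$, and they tile a rectangle
with two rows and at least two columns.
\item[(III)] Its ribbons are $312,231312,\dots,231312,231$, and they tile a
rectangle with three rows.
\end{enumerate}
\end{prop}

We call these bricks \emph{horizontal} and their transposes \emph{vertical},
and we call $a$ the \emph{special colour}. For example, the horizontal bricks
$L_a,S_a,J_a$ for $a=1,2,3$ and the brick $312,231312,231$ are
\[
\begin{smallmatrix}1&2&4&5&8\\3&4&6&7&9\end{smallmatrix}\qquad
\begin{smallmatrix}1&2&4&5&7\\3&5&6&8&9\end{smallmatrix}\qquad
\begin{smallmatrix}1&3&4&6&7\\2&5&6&8&9\end{smallmatrix}\qquad
\begin{smallmatrix}1&2&4&5\\3&4&6&7\\5&6&8&9\end{smallmatrix}.
\]
A monomino may end one brick and begin another. Every other ribbon lies in at
most one brick.

\begin{proof}
For short ribbons the first assertion follows from the remarks above.

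Let $X=S_a$, with cells $x_1,\dots,x_4$. By \eqref{Eq_cases} a plain pair has
$Z=\{x_1\}$. A locked pair has either $Z=\{x_3\}$ and $Y$ a monomino, or
$Z=\{x_3,x_4\}$ and $Y=\E\N\cdots$. In particular $x_2^+$ does not have level
$c+1$. For $a=1,2$, statements (R1) and (R2) place $a^+$ at $x_3^+$. For
$a=3$, statement $(*)$ places $3^+$ either at $x_3^+$, in which case $Y$ cannot
begin with an east step, or at $x_4^+$ in a square of row type, in which case
$x_3^+$ holds $2^+$. So $X$ is locked to exactly one ribbon $Y$ of the next
level. This is either the monomino $a$, or a ribbon which begins with the
steps $\E\N$ and with the same two colours as $S_a$.

Let $X=231312$, with cells $x_1,\dots,x_6$. Again \eqref{Eq_cases} shows that
$x_2^+$ does not have level $c+1$, and that in a locked pair $Z$ contains
$x_3$ or $x_5$. By (R1) and (R2) the cells $x_5^+$ and $x_3^+$ hold $1^+$ and
$2^+$, and then $(*)$ places $3^+$ at $x_4^+$. So $X$ is locked to exactly one
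ribbon of the next level, and by \eqref{Eq_cases} this is $231$ or $231312$.

By the half-turn, each of these long ribbons is also locked to exactly one
ribbon of the previous level. For $231312$ it is $312$ or $231312$. For $S_a$
it is the monomino $a$, or it ends with the steps $\N\E$ and with the same two
colours as $S_a$. It follows that a tetromino is never locked to a hexomino,
and that two locked tetrominoes have the same colour word. Together with
transposition this proves the first sentence of the proposition, and shows
that every brick containing a long ribbon has the stated form.

A brick with two short ribbons is a $2\times2$ square or, up to transposition,
a rectangle with two rows and three columns tiled by two bent trominoes. A
square consisting of a tromino followed by a monomino has six fillings, namely
the three $(L_a,a)$ and their three transposes. The same holds for a monomino
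followed by a tromino, with $(a,J_a)$. The rectangle has four fillings. These
are the three $(L_a,J_a)$ and $(213,132)$, which is the transpose of the brick
$(312,231)$ of type III.
\end{proof}

The last paragraph also shows that the type, the orientation and the special
colour of a brick are determined by its entries.

\section{Factorisation of tableaux}\label{Sec_factor}

We now convert tableaux into colourings of patterns. The rule for cubes will
then follow from Proposition~\ref{Prop_Kempe}.

\subsection{Skeletons}
The \emph{skeleton} of a nonzero tableau consists of its shape, the level of
each cell, and the type and orientation of each brick. It determines the
ribbons, the locked pairs and the free trominoes. We write $\sh(K)$ for the
shape of a skeleton $K$, which from now on is a partition, and $f(K)$ for its
number of free trominoes.

\begin{theorem}\label{Thm_factor}
Let $K$ be a skeleton. There are a pattern $P_K$, an integer $\gamma_K$ and a
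bijection $T\mapsto(A,\varepsilon)$ from the nonzero tableaux with skeleton
$K$ to the pairs consisting of a colouring $A$ of $P_K$ with nonzero word and
an element $\varepsilon\in\{0,1\}^{f(K)}$, with the following properties. The
bit word of $T$ is $\varepsilon$, the words $w(T)$ and $v(A)$ are equivalent,
and
\begin{equation}\label{Eq_invFactor}
\inv(w(T))=\inv(v(A))+\gamma_K+\sum_{i=1}^{f(K)}(1+\varepsilon_i).
\end{equation}
If $P_K$ is full then $\gamma_K$ is divisible by three.
\end{theorem}

\subsection{Proof of Theorem~\ref{Thm_factor}}
We first construct the pattern, and then compare the two words one pair of
ribbons at a time.

\subsubsection{Construction of the pattern}
Let $X_0,\dots,X_r$ be a horizontal brick. We divide the letters of each of
its ribbons $X$ into a \emph{head} $X'$ and a \emph{tail} $X''$.
\begin{itemize}
\item The ribbon $X_0$ has empty head.
\item A tetromino $S_a$ has head $\{a\}$ and tail $\{1,2,3\}$.
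\item A hexomino has head and tail both equal to $\{1,2,3\}$.
\item In type II, if $X_r=J_a$ and $X_{r-1}$ is not a monomino, then $X_r$ has
head $\{a\}$ and its other two colours form the tail. We call such a tromino
\emph{divided}.
\item In every other case $X_r$ has empty tail.
\end{itemize}
The nonempty heads and tails are the blocks of these ribbons. For a locked
pair $(X,Y)$ in the brick we order them as
\begin{equation}\label{Eq_order}
X',\ Y',\ X'',\ Y''.
\end{equation}
In a vertical brick we use the same blocks as in its transpose, in the reverse
order. A ribbon which lies in no brick forms a single block.

Fix $c$ and list the ribbons of levels $c$ and $c+1$ according to their first
diagonals, which are distinct by Subsection~\ref{Sec_locked}. Two locked
ribbons are neighbours in this list. Indeed, a ribbon between them would have
the level of the later one, and its diagonals would lie strictly inside those
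of the earlier one. The earlier ribbon would then be locked to two ribbons of
the same level. Now replace each ribbon in the list by its blocks, in the
order just assigned to them, interleaving the blocks of each locked pair as
prescribed above. This totally orders the blocks of levels $c$ and $c+1$.

The orders obtained for $(c-1,c)$ and $(c,c+1)$ agree on level $c$. By
inserting one level at a time we can therefore extend all of them to a single
total order on the blocks. Fix such an extension. The levels and sizes of the
blocks, in this order, depend only on $K$ and form the pattern $P_K$.

\subsubsection{Fillings of the skeleton}
A \emph{filling} of $K$ is a choice of a bit for each free tromino, a special
colour for each brick of type II, and a set of colours for each monomino and
domino, such that the monominoes in a brick carry its special colour. A
filling determines an array $T$, a bit word $\varepsilon$ and a colouring $A$
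of $P_K$, and it can be recovered from $(A,\varepsilon)$. By
Proposition~\ref{Prop_bricks} every nonzero tableau with skeleton $K$ comes
from a unique filling.

We claim that the array $T$ of any filling is square-strict. Its rows and
columns clearly increase. A square whose diagonal levels differ by at least
two causes no difficulty, so let these levels be $c$ and $c+1$. Suppose that
the square has two cells of each level. Then its north-west colour is at most
$2$ and its south-east colour is at least $2$. If both equal $2$ then the
other entries are $3$ and $1^+$, as required by \eqref{Eq_squares}.

The list of bricks is invariant under both symmetries, so in the remaining
case we may suppose that three cells have level $c$. The north-west colour is
then $1$, and the square is allowed unless its south-east colour is $1$ and
the three cells form a factor $313$. Up to transposition this factor occurs
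only in $S_3$ and in $231312$, where the south-east colour is $2$ or $3$. This
proves the claim. The nonzero tableaux with skeleton $K$ are therefore exactly
the arrays of those fillings for which $w(T)$ is nonzero.

\subsubsection{Comparison of the words}
Fix a filling, and consider two ribbons of equal or consecutive levels which
are not locked. We claim that each letter of the ribbon which begins first is
read before each letter of the other ribbon differing from it by at most
three. This is true in $v(A)$ by construction. It is clear in $w(T)$ if the
ribbons share no diagonal. Otherwise the pair is plain, and after transposing
we are in the fourth case of \eqref{Eq_cases}, where $Y$ begins first. If
$\zeta=\varnothing$ then only the shared diagonal matters. Its two letters
differ by three only if both have colour $2$, and then the square has row
type. If $\zeta=\E$ then, shifting levels so that $c=0$, the row $123$ lies
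directly above the row $456$ and the claim is immediate.

Next let $(X,Y)$ be a locked pair in a horizontal brick, again with $c=0$. If
both ribbons are long then the restriction of $w(T)$ to them is as follows,
with bars separating the diagonals:
\begin{equation}\label{Eq_words}
\begin{array}{ll}
\text{type II, } a=1: & 1\mid3\mid4\,1\mid6\,2\mid4\mid5,\\
\text{type II, } a=2: & 2\mid3\mid5\,1\mid6\,2\mid4\mid5,\\
\text{type II, } a=3: & 2\mid3\mid5\,1\mid6\,3\mid4\mid6,\\
\text{type III}: & 2\mid3\mid5\,1\mid6\,3\mid4\,1\mid6\,2\mid4\mid5.
\end{array}
\end{equation}
The other locked pairs arise from these by the following changes. If $X=L_a$,
the first two letters are replaced by the single letter $3$, $3$ or $2$ for
$a=1,2,3$ respectively. If $Y=J_a$, the last two letters are replaced by $5$,
$4$ or $4$. A monomino $X$ contributes only the letter $a$, read last on the
fourth diagonal. A monomino $Y$ contributes only $a+3$, read first on the
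third diagonal. In type III one deletes the first three letters of $X$ if $X$
is a tromino, and the last three letters of $Y$ if $Y$ is a tromino.

For the pairs in \eqref{Eq_words}, the order \eqref{Eq_order} gives the word
$a,\,a+3,\,123,\,456$ in type II and $123,\,456,\,123,\,456$ in type III.
In each case every colour has the same subword as in \eqref{Eq_words}, and
this remains so after each of the changes just listed. Vertical bricks follow
by reversal. Together with the statement about pairs which are not locked,
this shows that $w(T)$ and $v(A)$ are equivalent.

\subsubsection{Counting inversions}
The \emph{excess} of a ribbon is the number of inversions among its letters in
$w(T)$ minus the corresponding number in $v(A)$. The excess of a pair of
ribbons is defined likewise, using inversions with one letter in each. By the
previous step a pair which is not locked has excess zero. A ribbon in no brick
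has excess $0$ if it is a row, $\binom k2$ if it is a column of $k$ cells, and
$1+\varepsilon_i$ if it is the $i$-th free tromino. Monominoes always have
excess zero. To prove \eqref{Eq_invFactor} it remains to show that the total
excess of the ribbons and locked pairs of a brick is independent of its
special colour.

For a horizontal brick of type II we read the following excesses from
\eqref{Eq_words}. In the last three columns $\bullet$ denotes a ribbon which
is not a monomino.
\[
\begin{array}{c|ccc|ccc}
 & L_a & S_a & \text{divided }J_a & (\bullet,\bullet) & (a,S_a) &
(\bullet,a)\\\hline
a=1,2 & 2 & 2 & 1 & -1 & 0 & -1\\
a=3 & 1 & 0 & 0 & 1 & 1 & 0
\end{array}
\]
In passing from the first row to the second, the excess of a ribbon $\bullet$
falls by the number of locked pairs containing it. The excess of a pair rises
by the number of its members which are not monominoes. The total is therefore
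unchanged. The only brick not covered by the table is $(a,J_a)$. Its words
$4615$, $5624$, $5634$ have $1$, $2$, $3$ inversions, while $4561$, $4562$,
$4563$ have $0$, $1$, $2$. So its total excess is always one.

In a horizontal brick of type III each tromino has excess $2$, each hexomino
has excess $7-3=4$, and each locked pair has excess $2-3=-1$. With $h$
hexominoes the total is $4+4h-(h+1)=3h+3$.

Transposing a brick reverses its word and the order of its blocks, but the
letters within a block remain increasing. So if a horizontal brick has total
excess $x$, its transpose has total excess $\sum\binom k2-x$, where the sum is
over the sizes $k$ of the blocks. This proves \eqref{Eq_invFactor}. If $P_K$
is full then there are no dominoes and no bricks of type II, and every
contribution to $\gamma_K$ is divisible by three.

\subsubsection{Surjectivity}
Finally, let $A$ be any colouring of $P_K$ with nonzero word. We must show
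that it comes from a filling, and only bricks of type II impose any condition.
The head of a tetromino is a letter $m$ which is repeated in its tail. By
construction, the only block of the next level between the two is the head of
the next ribbon. This is a single letter, which must therefore be $m+3$. The
only block of the previous level between them is the tail of the previous
ribbon, so if that ribbon is a monomino then its letter is $m-3$. Hence all
one-letter blocks of the brick have the same colour. (A brick without
tetrominoes has just one such block.) No block of the next level lies between
the head and tail of a divided tromino, so these have no letter in common.
Thus $A$, together with any $\varepsilon$, comes from a filling, and the
theorem is proved. \qed

\subsection{Proof of Theorem~\ref{Thm_main}}
Let $K$ be the skeleton of some tableau in $\B(\theta)$. By
Theorem~\ref{Thm_factor}, the tableaux in $\B(\theta)$ with skeleton $K$
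correspond to $\Col(P_K;\theta)\times\{0,1\}^{f(K)}$.

Suppose first that $P_K$ is not full. The non-full blocks belong to
monominoes, dominoes, tetrominoes and divided trominoes. We claim that the
pivot does not belong to a divided tromino. If it did, and had level $c$, then
among the blocks of levels $c-1$ and $c$ it would be preceded only by full
blocks and followed immediately by a full block of level $c-1$. A colour in
the pivot and a colour outside it would then have different restrictions to
these two levels. This is impossible for a word in $W(\theta)$.

So the pivot belongs to the first ribbon whose size is not divisible by three,
and $T$ is leading if and only if $A$ is leading. By \eqref{Eq_invFactor} and
Proposition~\ref{Prop_Kempe}(ii), the tableaux with skeleton $K$ fall into
triples with spins $j,j+1,j+2$, in each of which only the first is leading.

Suppose now that $P_K$ is full, so that all ribbons have size divisible by
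three. There is one tableau for each $\varepsilon$. By
Proposition~\ref{Prop_Kempe}(i) its spin is
$\gamma_K+\sum_i(1+\varepsilon_i)$, where $3\mid\gamma_K$. The bit words
\[
(10)^r00u,\qquad(10)^r01u,\qquad(10)^r11u
\]
again form a triple with consecutive spins, in which only the first is
leading. If $f(K)=2r$ then the only word left over is $(10)^r$, which is
leading and has spin $\gamma_K+3r$. If $f(K)=2r+1$ then the words left over
are $(10)^r0$ and $(10)^r1$. Neither is leading, and their spins are
$\gamma_K+3r+1$ and $\gamma_K+3r+2$.

To a Laurent polynomial $g(q)$ associate the class function on
$\mathfrak{S}_3$ which takes the values $g(1)$, $g(-1)$ and $g(\xi)$ on the
identity, the transpositions and the $3$-cycles. The three kinds of group
found above give
\[
q^j(1+q+q^2)\mapsto\sgn^j+\chi^{(2,1)},\qquad
q^{3j}\mapsto\sgn^{3j},\qquad
q^{3j}(q+q^2)\mapsto\chi^{(2,1)}.
\]
Thus each leading tableau $T$ contributes $\sgn^{\spin(T)}$, and each tableau
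whose spin is congruent to $1$ modulo $3$ contributes $\chi^{(2,1)}$. On the
other hand, Lemma~\ref{Lem_spec} and the identity
$p_\rho=\sum_\mu\chi^\mu(\rho)s_\mu$ show that
\[
\langle F_\theta(q),s_\nu\rangle\mapsto
\sum_{\abs{\mu}=3}\langle s_\mu\circ s_\theta,s_\nu\rangle\,\chi^\mu .
\]
Comparing the coefficients of the three irreducible characters completes the
proof. \qed

\section{Variations on the rule}\label{Sec_var}

We end with two applications and a remark on higher powers.

\subsection{Web immanants}
We first recall what we need from \cite{Pyl10}. A \emph{web} of size $n$ is a
directed planar graph in a rectangle, with $n$ univalent sources on one side
and $n$ univalent sinks on the opposite side, whose other vertices are
trivalent sources or sinks. Closed loops are allowed. Kuperberg's rules
\cite{Kuperberg96} replace a loop by a factor $3$, a bigon by twice an edge,
and a square by the sum of its two smoothings. They write any web $D'$
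uniquely as a sum $\sum_D[D':D]\,D$ over irreducible webs, with nonnegative
integer coefficients.

Let $g$ be a colouring of the sources and sinks, with $I_a$ and $I_a'$ the
sets of sources and of sinks of colour $a$, and assume that
$\abs{I_a}=\abs{I_a'}$ for all $a$. Let $\ell(D,g)$ be the number of ways of
colouring the edges of $D$, in agreement with $g$, so that the three edges at
each trivalent vertex have distinct colours. By \cite[\S\S3 and 5]{Pyl10} we
have $\ell(D',g)=\sum_D[D':D]\,\ell(D,g)$, the functions $\ell(D,\cdot)$ for
irreducible $D$ are linearly independent, and the \emph{web immanants} of an
$n\times n$ matrix $M$ satisfy
\begin{equation}\label{Eq_minors}
\prod_{a=1}^3\det M_{I_a,I_a'}=\sum_D\ell(D,g)\Imm_D(M).
\end{equation}
In particular they are determined by \eqref{Eq_minors}.

A \emph{generalised Jacobi--Trudi matrix} has the form
$H=(h_{\beta_j-\alpha_i})_{1\leq i,j\leq n}$, where we may take $\alpha$ and
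$\beta$ to be weakly increasing sequences in $\mathbb{Z}+\frac12$. Given a
skeleton $K$, give the $t$-th rung of the ladder of $P_K$ the weight $k_t$,
and give the bottom edge at position $x$ the weight
$\abs{\{i:\alpha_i=x\}}$. The other weights are determined by conservation of
flow. We say that $K$ \emph{fits} $H$ if all weights lie in $\{0,1,2,3\}$ and
the top edge at each $x$ has weight $\abs{\{j:\beta_j=x\}}$.

If $K$ fits $H$, split each bottom and top edge of weight two or three into
edges of weight one by a fixed binary tree. Then delete the edges of weight
zero or three, reverse those of weight two, and erase the vertices of degree
zero or two. The result is a web $D_K$ of size $n$. The following implies
Theorem~\ref{Thm_webIntro}.

\begin{theorem}\label{Thm_web}
For every irreducible web $D$ and generalised Jacobi--Trudi matrix $H$,
\[
\Imm_D(H)=\sum_{K\ \mathrm{fits}\ H}2^{f(K)}\,[D_K:D]\,s_{\sh(K)}.
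\]
\end{theorem}
\begin{proof}
Fix $g$ and a skeleton $K$. Consider triples of families of disjoint paths in
the ladder of $P_K$ which use the $t$-th rung $k_t$ times, the family of
colour $a$ leading from the positions $\alpha_i$, $i\in I_a$, to the positions
$\beta_j$, $j\in I_a'$. There are none unless $K$ fits $H$. If it does, give
each edge of weight one its colour and each edge of weight two its missing
colour. This is a bijection onto the colourings counted by $\ell(D_K,g)$. We
claim that
\begin{equation}\label{Eq_webSum}
\prod_{a=1}^3\det H_{I_a,I_a'}
=\sum_{K\ \mathrm{fits}\ H}2^{f(K)}\ell(D_K,g)\,s_{\sh(K)}.
\end{equation}
Both sides vanish if for some colour two initial or two final positions
coincide, or if the final positions cannot be reached by moving beads to the
right. Otherwise the Jacobi--Trudi formula gives
$\det H_{I_a,I_a'}=s_{\theta^a}$, where $\theta^a$ is a skew shape whose
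content words are the sequences of bead moves leading from the initial to the
final positions. The left-hand side is then $G_{\bth}(1)$. By
Theorem~\ref{Thm_Blasiak}, Lemma~\ref{Lem_bad} and Theorem~\ref{Thm_factor}
this equals $\sum_K2^{f(K)}\abs{\Col(P_K;\bth)}s_{\sh(K)}$, which proves
\eqref{Eq_webSum}. Now expand each $D_K$ in irreducible webs and compare with
\eqref{Eq_minors}.
\end{proof}

\subsection{Universal characters}
Let $\mathrm{o}_\la$ and $\mathrm{sp}_\la$ be the universal orthogonal and
symplectic characters \cite{KT87}. The reduction of their plethysms of small
degree to those of Schur functions goes back to Littlewood
\cite{Littlewood58}; see also \cite{ST94}. We record it in a subtraction-free
form. With $\perp$ denoting the adjoint of multiplication, put
\[
U_{\alpha\beta}:=(s_\alpha s_\beta)^\perp s_\la,\qquad
U_\alpha^+:=(h_2\circ s_\alpha)^\perp s_\la,\qquad
U_\alpha^-:=(e_2\circ s_\alpha)^\perp s_\la.
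\]
Write $\mu^+:=\mu$ and $\mu^-:=\mu'$, and fix any total order on partitions.

\begin{prop}\label{Prop_o}
For $\abs{\mu}=3$ the coefficient of $\mathrm{o}_\nu$ in
$s_\mu\circ\mathrm{o}_\la$ is the coefficient of $s_\nu$ in
\begin{multline*}
\chi^\mu(1)\sum_{\alpha<\beta<\gamma}
U_{\alpha\beta}U_{\alpha\gamma}U_{\beta\gamma}
+\sum_{\pm}\sum_{\alpha\neq\beta}
U_\alpha^\pm\,\big(s_{\mu^\pm/(1)}\circ U_{\alpha\beta}\big)\\
+\sum_{\pm}\sum_\alpha\Big(s_{\mu^\pm}\circ U_\alpha^\pm
+U_\alpha^\pm\,\big(s_{\mu^\pm/(1)}\circ U_\alpha^\mp\big)\Big).
\end{multline*}
\end{prop}
\begin{proof}
Let $d=\abs{\la}$, let $V$ be the natural representation of $\mathrm{O}_n$
with $n$ large, and let $V^{[d]}$ be the space of traceless tensors of degree
$d$. By Weyl's decomposition \cite[Chapter~V]{Weyl39}, $V^{\otimes3d}$ is the
direct sum, over partial matchings of the $3d$ positions, of the traceless
tensors in the unmatched positions. Its quotient $(V^{[d]})^{\otimes3}$ is the
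same sum over the matchings with no pair inside one of the three factors, and
this is compatible with the action of $\mathfrak{S}_d\wr\mathfrak{S}_3$.

The matchings between two given sets of size $k$ span the regular bimodule
$\bigoplus_\alpha S^\alpha\otimes S^\alpha$ of $\mathfrak{S}_k$. As the Specht
modules $S^\alpha$ are orthogonal, exchanging the two sets acts by the flip.
Now take the multiplicity space of $(S^\la)^{\otimes3}$. We obtain one summand
for each labelling of the sides of a triangle by partitions
$\alpha,\beta,\gamma$. Under $s_\nu\mapsto\mathrm{o}_\nu$ it corresponds to a
tensor product of three polynomial functors, one at each vertex, with
characters $U_{\alpha\beta}$, $U_{\alpha\gamma}$ and $U_{\beta\gamma}$. The
group $\mathfrak{S}_3$ acts through the symmetries of the triangle.

At a vertex whose two sides have the same label $\alpha$, exchanging these
sides is an involution $\tau$ whose eigenspaces have characters
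$U_\alpha^\pm$. Labellings with distinct labels form free orbits and give the
first sum. For labels $\alpha,\alpha,\beta$ with $\alpha\neq\beta$, the
stabiliser exchanges two factors and acts by $\tau$ on the third, which gives
the second sum. If all labels equal $\alpha$, then $\mathfrak{S}_3$ permutes
the three factors and odd permutations also apply $\tau^{\otimes3}$.
Decomposing each factor into the eigenspaces of $\tau$ gives the third sum.
\end{proof}

Each $U$ has a positive Schur expansion given by the rules of
Littlewood--Richardson and Carr\'e--Leclerc. The addition formula
$s_\mu\circ(F+G)=\sum_\rho(s_\rho\circ F)(s_{\mu/\rho}\circ G)$ then reduces
every term above to products of Schur functions and of their plethysms of
degree two and three. With Theorem~\ref{Thm_main} we therefore obtain a
positive rule for $s_\mu\circ\mathrm{o}_\la$. The symplectic case follows by
applying the involution $\omega$. This sends $\mathrm{o}_\nu$ to
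$\mathrm{sp}_{\nu'}$, and sends $s_\mu\circ\mathrm{o}_\la$ to
$s_\mu\circ\mathrm{sp}_{\la'}$ or $s_{\mu'}\circ\mathrm{sp}_{\la'}$ according
as $\abs{\la}$ is even or odd.

\subsection{Higher powers}
We do not obtain a rule for $h_k\circ s_\theta$ when $k\geq4$. Our argument
uses $k=3$ in Blasiak's theorem, in the classification of ribbons, and in the
fact that three values of $q$ account for all conjugacy classes of
$\mathfrak{S}_3$. A rule in higher degree would have to replace all three.

\end{document}
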